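\documentclass[12pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal{G}}
\newcommand{\Rib}{\mathcal{R}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title{\large\scshape A Sofic Approximation for Thompson's Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

At the end of the 1990's Mikhail Gromov \cite{Gromov}, and then Benjamin
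Weiss \cite{Weiss}, who supplied the name, singled out the \emph{sofic}
groups. These are the groups whose multiplication tables can be imitated by
permutations of a finite set, one finite portion at a time and with an
arbitrarily small proportion of errors. Counting arguments can be carried
over from the finite sets to the group, and this has had consequences in
symbolic dynamics \cite{Gromov,Weiss}, for Kaplansky's direct finiteness
conjecture \cite{ESdirect}, and for von Neumann algebras and
$L^2$-invariants \cite{EShyper}.

Amenable groups and residually finite groups are sofic. Most of the familiar
examples are assembled from these two classes by means of limits, extensions
with amenable quotient, graph products and wreath products
\cite{ESsofic,Cornulier,CHR,HayesSale}. In the other direction, the recent
counterexample to direct finiteness in \cite{OpenAIdirect} is a group that
is not sofic.

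Richard Thompson's groups $F\subseteq T\subseteq V$ have long been test
cases for the theory (see \cite{CFP} for the groups, and
\cite{Pestov,CapraroLupini} for surveys of soficity). All three are finitely
presented. The groups $T$ and $V$ are simple and nonamenable. Every proper
quotient of $F$ is abelian, and $F$ has now been shown to be nonamenable too
\cite{OpenAIF}. So none of the three is a limit of amenable groups. Our
first purpose is to show that they can be approximated by permutations all
the same.

\begin{theorem*}
Thompson's groups $F$, $T$ and $V$ are sofic.
\end{theorem*}

The construction is easy to describe. An element of $V$ is an instruction to
cut a finite piece from the top of the infinite binary tree and to sew in
another piece with the same number of vertices. If one tries to carry out
these instructions on \emph{finite} trees, then the leaves get in the way.
We shall carry them out instead at the root of a finite trivalent graph. A
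typical large trivalent graph is indistinguishable from the infinite tree
near its root, and the surgery is reversible and does not change the number
of vertices. So each element of $V$ very nearly permutes the finite set of
\emph{all} rooted trivalent graphs of a given size, taken up to isomorphism.

We shall also scatter a small proportion of labelled loose ends, or
\emph{legs}, through the graphs. They rarely occur near the root, but any
given ray from the root is very likely to run into one eventually. The legs
make it plain that a nontrivial element moves almost every graph. They also
allow us to carry out certain instructions that call for infinitely many
changes to the tree, and this leads to a more general result.

\begin{theorem*}
The almost automorphisms of a regular rooted tree that are locally prefix
replacements outside a closed set of Hausdorff dimension zero form a sofic
group. In particular the Higman--Thompson groups and R\"over's group are
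sofic.
\end{theorem*}

Our second purpose is to treat some well-known extensions of Thompson's
groups. An extension of one sofic group by another is not automatically
covered by the permanence results mentioned above. But our finite graphs
carry enough structure to record the kernels that concern us, in a
right-angled Artin group in one case, and in the mapping class group of a
closed surface in the other.

\begin{theorem*}
Every countable diagram group is sofic, and so is the braided Thompson group
of Brin and Dehornoy.
\end{theorem*}

The closest antecedent of the construction that we know of is the
description of $T$ as Penner's universal Ptolemy group \cite{Penner,Imbert},
which acts by flips on tessellations of the disc with a distinguished edge.
Flips of triangulations of finite surfaces are equally classical. What we
add is the observation that, with the uniform measure on all rooted graphs
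of a given size, such moves constitute a sofic approximation. The estimates
use the configuration model of Bollob\'as \cite{Bollobas}, in the form with
cyclic orderings that was studied by Brooks and Makover
\cite{BrooksMakover}. Our treatment of extensions follows the pattern of the
arguments for wreath products in \cite{HayesSale,GKEPsets,GKEPgraphs}.

The paper runs as follows. The groups are defined in Section~\ref{sec-words}
and the surgery in Section~\ref{sec-surgery}. In Section~\ref{sec-random} we
shall show that most graphs are suitable for surgery, and in
Section~\ref{sec-sofic} we shall deduce the first two theorems. The third is
proved in Sections~\ref{sec-diagram} and~\ref{sec-braided}.


\section{Words and Almost Automorphisms}
\label{sec-words}

This section introduces the groups, along with the notation that we shall
use for them.

Fix an integer $d\ge 2$; for Thompson's groups, $d=2$. A \emph{word} is a
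finite sequence in the alphabet $A=\{1,\dots,d\}$. We write $|w|$ for the
length of $w$, $\varnothing$ for the empty word, and $A^{\le R}$ for the set
of words of length at most $R$. Every word counts as a prefix of itself.

Let $C$ be the Cantor set of infinite sequences in $A$, in which two
distinct points are at distance $d^{-k}$ if their longest common prefix has
length $k$. The balls of $C$ are the \emph{cones} $wC$, and the isometries
of $C$ correspond to the automorphisms of the rooted tree of words.

\begin{definition}
Let $g$ be a homeomorphism of $C$. A nonempty word $w$ is \emph{admissible}
for $g$ if there are a word $g(w)$ and an isometry $g|_w$ of $C$ onto itself
such that
\[
   g(wz)=g(w)\,g|_w(z)\qquad (z\in C).
\]
It is \emph{regular} for $g$ if in addition $g|_w$ is the identity. We call
$g$ an \emph{almost automorphism} if every sufficiently long word is
admissible for it.
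\end{definition}

The word $g(w)$ is nonempty, and it is determined by the relation
$g(wC)=g(w)C$. The following rules are immediate from the displayed formula.

\begin{lemma}
\label{lem-rules}
Let $g$ and $h$ be homeomorphisms of $C$, and let $w$ be admissible for $h$.
\begin{enumerate}[\rm (a)]
\item Every word that has $w$ as a prefix is admissible for $h$.
\item The word $w$ is admissible for $gh$ if and only if $h(w)$ is
admissible for $g$, and then $(gh)(w)=g(h(w))$.
\end{enumerate}
The same holds with ``regular'' in place of ``admissible'' throughout. If
$w$ is regular for $h$, then $h(wv)=h(w)v$ for every word $v$. \qed
\end{lemma}

\begin{definition}
The \emph{singular set} $\Sing(g)$ of an almost automorphism $g$ is the
closed set of all points of $C$ that have no prefix that is regular for $g$.
\end{definition}

\begin{definition}
A closed subset of $C$ is \emph{thin} if for all $\theta\in(0,1)$ and
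$\eta>0$ it can be covered by finitely many cones $w_iC$ with
$\sum_i\theta^{|w_i|}<\eta$. We shall denote by $\G_d$ the set of almost
automorphisms whose singular sets are thin.
\end{definition}

By compactness, a closed set is thin exactly when its Hausdorff dimension is
zero. So finite sets are thin, and thinness is preserved by finite unions
and by bi-Lipschitz homeomorphisms. Almost automorphisms are bi-Lipschitz,
and Lemma~\ref{lem-rules} gives
\[
  \Sing(gh)\subseteq \Sing(h)\cup h^{-1}\Sing(g)
  \quad\text{and}\quad
  \Sing(h^{-1})=h\Sing(h).
\]
It follows that $\G_d$ is a group.

\begin{examples}
\label{ex-groups}
The almost automorphisms with empty singular set form the Higman--Thompson
group $V_d$. Thompson's group $V$ is $V_2$, and $F$ and $T$ are subgroups of
it by way of binary expansions \cite{CFP}. The Higman--Thompson group
$V_{d,r}$ with $r$ roots is the subgroup of $V_d$ that is supported on a
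union of $r$ disjoint cones.

An isometry $g$ of $C$ has \emph{subexponential activity} if the number
$\alpha_k$ of words $w$ of length $k$ with $g|_w\ne 1$ grows
subexponentially (compare \cite{Sidki}). The corresponding $\alpha_k$ cones
cover $\Sing(g)$, and $\alpha_k\theta^k\to0$ for every $\theta<1$, so
$g\in\G_d$. Hence $\G_d$ contains the Nekrashevych group
$\langle V_d,H\rangle$ of every self-similar group $H$ that is generated by
such isometries \cite{Nekrashevych}. The generators of the first Grigorchuk
group have bounded activity, and in that case $\langle V_2,H\rangle$ is
R\"over's finitely presented simple group \cite{Rover}.
\end{examples}

\begin{definition}
By a \emph{tree} we shall mean a finite, nonempty set $D$ of words that is
closed under taking prefixes. Its \emph{frontier} is
\[
  \partial D=\{\, wa : w\in D,\ a\in A,\ wa\notin D\,\}.
\]
\end{definition}

The cones $uC$ with $u\in\partial D$ partition $C$, and each partition of
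$C$ into two or more cones comes from a unique tree. So if every word in
$\partial D$ is admissible for $g$, then there is a unique tree, which we
shall call $gD$, with
\[
  \partial(gD)=\{\,g(u):u\in\partial D\,\}.
\]
Since $|\partial D|=1+(d-1)|D|$, we have
\begin{equation}
\label{eq-size}
  |gD|=|D| .
\end{equation}


\section{Surgery on Ribbon Graphs}
\label{sec-surgery}

We shall now define the finite sets on which $\G_d$ is going to act
approximately. Their elements are graphs with a cyclic ordering of the
half-edges at each vertex. The cyclic ordering lets us number the ways out
of a vertex, whichever way we came in.

\begin{definition}
Let $k\ge0$ and let $L$ be a finite set. A \emph{ribbon graph} with $k$
vertices and with \emph{legs} $L$ consists of the following:
\begin{enumerate}[\rm (a)]
\item a set $\{o\}\sqcup L\sqcup Y$ of \emph{half-edges}, where $o$ is
called the \emph{root};
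\item a permutation $\tau$ of $Y$ with exactly $k$ cycles, all of length
$d+1$, called the \emph{vertices}; and
\item a fixed-point-free involution $\iota$ of the set of all half-edges,
called the \emph{matching}.
\end{enumerate}
The graph is \emph{connected} if every half-edge can be reached from $o$ by
applications of $\tau$ and $\iota$. An \emph{isomorphism} of ribbon graphs
is a bijection of half-edges that respects $\tau$ and $\iota$, and that
fixes the root and each individual leg. We shall denote by $X(k,L)$ the
finite set of isomorphism classes of connected ribbon graphs with $k$
vertices and with legs $L$.
\end{definition}

Because the root is fixed, there is at most one isomorphism between two
connected ribbon graphs. So no harm will come from using the same letter for
a connected graph and for its class.

\begin{definition}
Let $x$ be a ribbon graph. Put $e_x(\varnothing)=\iota(o)$, and whenever
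$e_x(w)$ is defined and belongs to a vertex, put
\[
   e_x(wa)=\iota\,\tau^a\, e_x(w)\qquad (a\in A).
\]
We shall say that $w$ \emph{arrives} at a vertex, at a leg or at the root,
according as $e_x(w)$ belongs to that vertex, is that leg, or is the root. A
tree $D$ is \emph{embedded} in $x$ if its words all arrive at vertices, and
no two of them arrive at the same vertex.
\end{definition}

Suppose that $D$ is embedded in $x$. The half-edges of the vertices at which
its words arrive can be labelled, without repetition, as
\[
  (w,a)=\tau^a e_x(w)\qquad (w\in D,\ 0\le a\le d).
\]
The matching includes the pairs
\begin{equation}
\label{eq-tree-matching}
  o\leftrightarrow(\varnothing,0)
  \qquad\text{and}\qquad
  (w,a)\leftrightarrow(wa,0)\quad (a\in A,\ wa\in D).
\end{equation}
This leaves one half-edge $(w,a)$ for each word $u=wa$ in $\partial D$,
which we shall call the \emph{exit} at $u$. It is matched with $e_x(u)$.
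This may be a leg, or another exit, or a half-edge of some other vertex. But
by \eqref{eq-tree-matching} it is not the root.

\begin{definition}
Let $g\in\G_d$ and $x\in X(k,L)$. A tree $D$ is \emph{adapted} to $(g,x)$ if
\begin{enumerate}[\rm (a)]
\item $D$ is embedded in $x$;
\item every word in $\partial D$ is admissible for $g$; and
\item every word in $\partial D$ either is regular for $g$ or arrives at a
leg of $x$.
\end{enumerate}
\end{definition}

\begin{definition}
\label{def-surgery}
If $D$ is adapted to $(g,x)$, then form a new ribbon graph $gx$ as follows.
Delete the vertices at which the words of $D$ arrive. For each $w\in gD$
insert a new vertex, with new half-edges $(w,0),\dots,(w,d)$ in that cyclic
order, and match these according to \eqref{eq-tree-matching}, with $gD$ in
place of $D$. Keep all the matched pairs of $x$ other than those in
\eqref{eq-tree-matching}, but wherever the old exit at $u\in\partial D$
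occurs in one of them, substitute the new exit at $g(u)$. If no tree is
adapted to $(g,x)$, then $gx$ is undefined.
\end{definition}

The graph $gx$ is connected, since we have exchanged one connected piece for
another with the same attachments. By \eqref{eq-size} it has $k$ vertices.
So $gx\in X(k,L)$.

\begin{example}
Let $d=2$, and let $g\in F$ be given by
\[
   11z\mapsto 1z,\qquad 12z\mapsto 21z,\qquad 2z\mapsto 22z .
\]
The tree $D=\{\varnothing,1\}$ is adapted to $(g,x)$ whenever it is embedded
in $x$, and $gD=\{\varnothing,2\}$. The surgery contracts the edge between
the two vertices of $D$ and expands it again in the other direction. In the
dual triangulation this is the flip of a diagonal.
\end{example}

\begin{lemma}
\label{lem-independent}
The element $gx\in X(k,L)$ does not depend on the choice of adapted tree.
\end{lemma}

\begin{proof}
Let $D$ be adapted to $(g,x)$, and let $D_0$ be the set of all words that
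arrive at vertices of $x$ and are not regular for $g$. The set $D_0$
contains the empty word and is closed under taking prefixes. By condition
(c) it contains no word of $\partial D$, and therefore $D_0\subseteq D$.

Every word of $D\setminus D_0$ is regular for $g$. If $D_1$ is a tree with
$D_0\subseteq D_1\subseteq D$, then each word of $\partial D_1$ lies in
$\partial D$ or in $D\setminus D_0$, and so $D_1$ is adapted. Since $D_0$
does not depend on $D$, it remains to compare two adapted trees $D_1$ and
$D_2=D_1\cup\{u\}$, where $u$ is regular for $g$.

In this case $g(ua)=g(u)a$ for all $a\in A$, so that
$gD_2=gD_1\cup\{g(u)\}$. Surgery along $D_1$ keeps the old vertex at $u$,
while surgery along $D_2$ replaces it with a new vertex at $g(u)$ that has
the same attachments in the same order. The map that sends the old half-edge
$(u,a)$ to the new half-edge $(g(u),a)$, for $0\le a\le d$, and is otherwise
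the identity, is an isomorphism between the two results.
\end{proof}

\begin{lemma}
\label{lem-composition}
Let $g,h\in\G_d$, and let $D$ be adapted to $(h,x)$.
\begin{enumerate}[\rm (a)]
\item The tree $hD$ is embedded in $hx$. If $u\in\partial D$ arrives at a
leg of $x$, then $h(u)$ arrives at the same leg of $hx$.
\item If $D$ is also adapted to $(gh,x)$, then $hD$ is adapted to $(g,hx)$,
and $g(hx)=(gh)x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) is built into Definition~\ref{def-surgery}. For (b), let
$u\in\partial D$. It is admissible for $h$ and for $gh$, so $h(u)$ is
admissible for $g$ by Lemma~\ref{lem-rules}. If $u$ arrives at a leg of $x$,
then $h(u)$ arrives at a leg of $hx$. Otherwise $u$ is regular for $h$ and
for $gh$, and so $h(u)$ is regular for $g$. Hence $hD$ is adapted to
$(g,hx)$.

The two surgeries in succession replace $D$ by $g(hD)=(gh)D$, and they
substitute the exit at $g(h(u))=(gh)(u)$ for the exit at $u$. This is the
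surgery that defines $(gh)x$.
\end{proof}

\begin{corollary}
\label{cor-permutation}
For each $h\in\G_d$ the partially defined map $x\mapsto hx$ is injective,
and so it extends to a permutation of $X(k,L)$.
\end{corollary}

\begin{proof}
Every tree that is embedded in $x$ is adapted to $(1,x)$, and gives $1x=x$.
So by Lemma~\ref{lem-composition}, $h^{-1}(hx)=x$ whenever $hx$ is defined.
\end{proof}

We shall fix one such extension for each $h$, $k$ and $L$, and denote it by
$\sigma_h$.


\section{Random Ribbon Graphs}
\label{sec-random}

Our next task is to show that adapted trees exist for most graphs, provided
that the numbers of vertices and legs are suitably chosen.

\begin{definition}
Let $\Sigma$ be a set of words, possibly infinite, that is closed under
taking prefixes and contains $A^{\le R}$. Its \emph{limit set} is the closed
set of all points of $C$ whose prefixes all lie in $\Sigma$. A ribbon graph
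$x$ is \emph{$(\Sigma,R)$-good} if
\[
   D_x=\{\, w\in\Sigma : \text{$w$ arrives at a vertex of $x$}\,\}
\]
is a finite tree that contains $A^{\le R}$ and is embedded in $x$.
\end{definition}

\begin{proposition}
\label{prop-good}
If the limit set of $\Sigma$ is thin, then for every $\eta>0$ there exist
$k$ and $L$ such that $X(k,L)$ is nonempty and a proportion at least
$1-\eta$ of its members are $(\Sigma,R)$-good.
\end{proposition}

We shall prove this after two lemmas about the configuration model
\cite{Bollobas}. Fix $\varepsilon\in(0,1)$. For each $n\ge1$ choose a
nonnegative integer $m_n$ so that $1+m_n+(d+1)n$ is even, and so that
\[
  \lim_{n\to\infty}\frac{m_n}{m_n+(d+1)n}=\varepsilon .
\]
Take a root, $m_n$ legs and $n$ vertices, and choose the matching $\iota$
uniformly at random. Denote the resulting ribbon graph, which need not be
connected, by $\mathbf{x}_n$.

\begin{lemma}
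\label{lem-local}
As $n\to\infty$ the following hold.
\begin{enumerate}[\rm (a)]
\item For each fixed $N$, the probability that two distinct words in
$A^{\le N}$ arrive at the same vertex of $\mathbf{x}_n$ tends to $0$.
\item For each fixed word $w$, the probability that $w$ arrives at a vertex
of $\mathbf{x}_n$ tends to $(1-\varepsilon)^{|w|+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal those half-edges $e_{\mathbf{x}_n}(w)$, with $|w|\le N$, that are
defined, one at a time and in order of increasing $|w|$. Stop if one of them
belongs to a vertex that has already been visited. There are at most
$M=|A^{\le N}|$ steps.

Until we stop, each step asks for the partner of a half-edge that has not
yet been matched. Given the earlier steps, that partner is uniformly
distributed among the other unmatched half-edges. There are at least
$m_n+(d+1)n-2M$ of these, and at most $(d+1)M$ of them belong to visited
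vertices. So at each step the conditional probability of stopping is
$O(1/n)$, which proves (a).

Moreover at each step the conditional probability of reaching a new vertex
is $1-\varepsilon+o(1)$, uniformly in the earlier steps. Running the same
procedure along the $|w|+1$ prefixes of $w$ alone, we obtain (b).
\end{proof}

\begin{lemma}
\label{lem-uniform}
Conditioned on having $k$ vertices and the set of legs $L$, the connected
component of the root in $\mathbf{x}_n$ is uniformly distributed on
$X(k,L)$.
\end{lemma}

\begin{proof}
Let $x\in X(k,L)$. There are
\[
   n(n-1)\cdots(n-k+1)\,(d+1)^k
\]
injections from the half-edges of $x$ to those of $\mathbf{x}_n$ that fix
the root and the legs and respect $\tau$. A matching whose root component is
isomorphic to $x$ determines exactly one such injection, since the
isomorphism is unique. Conversely an injection prescribes the matching on
its image, and the number of ways of matching the remaining half-edges
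depends only on $n$, $k$ and $|L|$. So all members of $X(k,L)$ are equally
likely.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-good}]
First choose $\varepsilon\in(0,1)$ so small that
\begin{equation}
\label{eq-epsilon}
   d^R\bigl(1-(1-\varepsilon)^{R+1}\bigr)<\eta/2 .
\end{equation}
Then use thinness to choose a finite set $\Pi$ of words whose cones cover
the limit set of $\Sigma$, and for which
\begin{equation}
\label{eq-cutset}
   \sum_{w\in\Pi}(1-\varepsilon)^{|w|}<\eta/2 .
\end{equation}
The words of $\Sigma$ that have no prefix in $\Pi$ form a prefix-closed set.
If this set were infinite, K\"onig's lemma would produce a point of the
limit set outside all the cones. So it is contained in $A^{\le N}$ for some
$N$.

By Lemma~\ref{lem-local}, \eqref{eq-epsilon} and \eqref{eq-cutset}, if $n$
is large, then with probability greater than $1-\eta$ all three of the
following hold in $\mathbf{x}_n$:
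\begin{enumerate}[\rm (i)]
\item every word of length $R$ arrives at a vertex;
\item no word of $\Pi$ arrives at a vertex; and
\item no two distinct words in $A^{\le N}$ arrive at the same vertex.
\end{enumerate}
If a word arrives at a vertex, then so do all its prefixes. Therefore (i)
and (ii) imply that $A^{\le R}\subseteq D_{\mathbf{x}_n}\subseteq A^{\le N}$,
and then (iii) implies that $D_{\mathbf{x}_n}$ is embedded.

So $\mathbf{x}_n$ is $(\Sigma,R)$-good with probability greater than
$1-\eta$. This event depends only on the component of the root. For at least
one value $(k,L)$ of the number of vertices and the set of legs in that
component, its conditional probability is also greater than $1-\eta$, and
Lemma~\ref{lem-uniform} completes the proof.
\end{proof}

\begin{remark}
In the limit the legs perform a percolation on the tree of words, and
\eqref{eq-cutset} is the usual first moment bound for extinction; compare
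\cite{Lyons}. The order of the choices matters. The legs have to be sparse,
so as to stay away from the root, and yet they have to cut off every ray in
$\Sigma$. It is for this reason that we ask for dimension zero.
\end{remark}


\section{Soficity}
\label{sec-sofic}

In this section we shall put together the results of the last two. We shall
use the definition of soficity in the following form.

\begin{definition}
\label{def-sofic}
A group $\Gamma$ is \emph{sofic} if for every finite set $E\subseteq\Gamma$
and every $\eta>0$ there are a finite nonempty set $X$ and permutations
$\sigma_g$ of $X$, for $g\in E$, such that a proportion at least $1-\eta$ of
the points $x\in X$ satisfy
\begin{enumerate}[\rm (a)]
\item $\sigma_g\sigma_hx=\sigma_{gh}x$ whenever $g,h,gh\in E$; and
\item $\sigma_gx\ne x$ whenever $g\in E$ and $g\ne1$.
\end{enumerate}
\end{definition}

For the sake of the later sections we shall prove a little more than this
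about $\G_d$.

\begin{definition}
For $x\in X(k,L)$ and $p\in C$, let $\lambda_x(p)\in L$ be the leg at which
some prefix of $p$ arrives. There is at most one such prefix; if there is
none, put $\lambda_x(p)=\infty$.
\end{definition}

Since isomorphisms fix the legs, $\lambda_x$ depends only on the isomorphism
class of $x$.

\begin{theorem}
\label{thm-model}
Let $E\subseteq\G_d$ and $Q\subseteq C$ be finite sets, let $R\ge0$, and let
$\eta>0$. There exist $k$ and $L$ such that $X(k,L)$ is nonempty and a
proportion at least $1-\eta$ of its members $x$ have the following
properties.
\begin{enumerate}[\rm (a)]
\item The tree $A^{\le R}$ is embedded in $x$, and $gx$ is defined for every
$g\in E$.
\item If $g,h,gh\in E$, then $g(hx)$ is defined and is equal to $(gh)x$.
\item The function $\lambda_x$ maps $Q$ injectively into $L$, and
$\lambda_{gx}(gp)=\lambda_x(p)$ for all $g\in E$ and $p\in Q$.
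\item If $g\in E$ and $g\neq1$, then $gx\ne x$.
\end{enumerate}
\end{theorem}

\begin{proof}
We are free to enlarge $Q$ and $R$. For each $g\ne1$ in $E$ choose a point
$p_g\in C$ with $gp_g\ne p_g$, and add $p_g$ and $gp_g$ to $Q$. Then
increase $R$ so that distinct points of $Q$ have distinct prefixes of length
$R$, and so that all words of length greater than $R$ are admissible for all
members of $E$.

Let $\Sigma$ consist of the words in $A^{\le R}$, the prefixes of the points
of $Q$, and the words that fail to be regular for some $g\in E$. This is a
finite union of prefix-closed sets, and its limit set is the thin set
\[
   Q\cup\bigcup_{g\in E}\Sing(g).
\]
In view of Proposition~\ref{prop-good}, it suffices to check (a)--(d) when
$x$ is $(\Sigma,R)$-good.

Let $u\in\partial D_x$. Then $|u|>R$, so $u$ is admissible for every
$g\in E$. If $u\notin\Sigma$, then $u$ is regular for every $g\in E$. If
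$u\in\Sigma$, then $u$ does not arrive at a vertex, since $u\notin D_x$. Nor
does it arrive at the root, since $D_x$ is embedded. So it arrives at a leg.
We conclude that the one tree $D_x$ is adapted to $(g,x)$ for every
$g\in E$. This proves (a), and (b) follows from
Lemma~\ref{lem-composition}.

Each $p\in Q$ has a unique prefix $u\in\partial D_x$. This prefix lies in
$\Sigma$, and so it arrives at a leg, namely $\lambda_x(p)$. Distinct points
of $Q$ have distinct such prefixes, because $|u|>R$, and distinct exits are
matched with distinct legs. So $\lambda_x$ is injective on $Q$. If $g\in E$,
then $g(u)$ is a prefix of $gp$, and by Lemma~\ref{lem-composition} it
arrives at the leg $\lambda_x(p)$ in $gx$. This proves (c).

Finally, if $g\ne1$ and $gx=x$, then
\[
   \lambda_x(gp_g)=\lambda_{gx}(gp_g)=\lambda_x(p_g),
\]
which contradicts the injectivity of $\lambda_x$ on $Q$. This proves (d).
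\end{proof}

\begin{theorem}
\label{thm-sofic}
The group $\G_d$ is sofic. In particular Thompson's groups $F$, $T$ and $V$,
the Higman--Thompson groups $V_{d,r}$, and R\"over's group are sofic.
\end{theorem}

\begin{proof}
By items (a), (b) and (d) of Theorem~\ref{thm-model}, the permutations
$\sigma_g$ from Corollary~\ref{cor-permutation} satisfy
Definition~\ref{def-sofic}. Soficity passes to subgroups, and so to the
groups in Examples~\ref{ex-groups}.
\end{proof}

The von Neumann algebra of a countable sofic group embeds into an ultrapower
of the hyperfinite $\mathrm{II}_1$ factor \cite{EShyper}. A finitely
presented sofic group that is stable in permutations is residually finite
\cite{GlebskyRivera}, and Thompson's groups are not residually finite. So we
obtain:

\begin{corollary}
The von Neumann algebras of $F$, $T$ and $V$ embed into an ultrapower of the
hyperfinite $\mathrm{II}_1$ factor. None of these three groups is stable in
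permutations. \qed
\end{corollary}

\begin{remark}
The argument does not apply to almost automorphisms whose singular sets have
positive dimension, and we make no claim about Nekrashevych groups in
general.
\end{remark}


\section{Diagram Groups}
\label{sec-diagram}

The remaining two sections concern groups that map to $\G_d$ with a large
kernel. We shall keep track of the kernel by means of an approximate
cocycle, and then appeal to the following elementary criterion.

\begin{lemma}
\label{lem-cocycle}
Let $\Gamma$ be a group. Suppose that for every finite set
$E\subseteq\Gamma$ and every $\eta>0$ there are a finite nonempty set $X$,
permutations $\sigma_\gamma$ of $X$ for $\gamma\in E$, a sofic group $K$,
and a function $c\colon E\times X\to K$, such that a proportion at least
$1-\eta$ of the points $x\in X$ satisfy the following conditions.
\begin{enumerate}[\rm (a)]
\item If $\gamma,\delta,\gamma\delta\in E$, then
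\[
  \sigma_{\gamma\delta}x=\sigma_\gamma\sigma_\delta x
  \quad\text{and}\quad
  c(\gamma\delta,x)=c(\gamma,\sigma_\delta x)\,c(\delta,x).
\]
\item If $\gamma\in E$ and $\gamma\ne1$, then $\sigma_\gamma x\ne x$ or
$c(\gamma,x)\ne1$.
\end{enumerate}
Then $\Gamma$ is sofic.
\end{lemma}

\begin{proof}
Apply Definition~\ref{def-sofic} to $\eta$ and the finite subset
$c(E\times X)$ of $K$, so as to obtain permutations $\sigma'_\kappa$ of a
finite set $X'$. The permutations
\[
   (x,x')\longmapsto\bigl(\sigma_\gamma x,\ \sigma'_{c(\gamma,x)}x'\bigr)
\]
satisfy the two conditions in Definition~\ref{def-sofic} at a proportion at
least $1-2\eta$ of the points of $X\times X'$.
\end{proof}

If $\Omega$ is a simple graph and $H$ is a group, then the \emph{graph
product} $H(\Omega)$ is the free product of copies of $H$, one for each
vertex of $\Omega$, modulo the relations that the copies at adjacent
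vertices commute. The graph product over an induced subgraph is a retract of
$H(\Omega)$. So if $\pi\colon\Omega'\to\Omega$ is a \emph{full embedding},
meaning an isomorphism onto an induced subgraph, then the homomorphism
$\pi_*\colon H(\Omega')\to H(\Omega)$ is injective. Ciobanu, Holt and Rees
proved that if $H$ is sofic and $\Omega$ is finite, then $H(\Omega)$ is
sofic \cite{CHR}.

\begin{theorem}
\label{thm-graph-wreath}
Let $G$ be a subgroup of $\G_d$, let $Z$ be a nonempty set, and let $\Omega$
be a set of functions $Z\to C$ that is closed under composition with the
elements of $G$. Declare two members of $\Omega$ to be adjacent if their
images are disjoint. If $H$ is a sofic group, then $H(\Omega)\rtimes G$ is
sofic.
\end{theorem}

\begin{example}
If $Z$ is a single point and $\Omega=C$, then $\Omega$ is a complete graph,
and the group in the theorem is the restricted permutational wreath product
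$\bigl(\bigoplus_C H\bigr)\rtimes G$.
\end{example}

The proof uses the legs to give names to the members of $\Omega$. In effect
it checks that the action on $\Omega$ is sofic in the sense of Gao,
Kunnawalkam Elayavalli and Patchell \cite{GKEPsets,GKEPgraphs}, although we
shall not need their results.

\begin{proof}[Proof of Theorem~\ref{thm-graph-wreath}]
Let $E$ be a finite subset of $H(\Omega)\rtimes G$ that contains $1$, and
let $\eta>0$. Write each $\gamma\in E$ as $g_\gamma a_\gamma$, with
$g_\gamma\in G$ and $a_\gamma\in H(\Omega)$. Choose a finite set
$\Omega_0\subseteq\Omega$ with $a_\gamma\in H(\Omega_0)$ for all
$\gamma\in E$, and put
\[
   \Omega_1=\bigcup_{\gamma\in E}g_\gamma^{-1}\Omega_0 .
\]
Choose a finite nonempty set $Z_0\subseteq Z$ so large that distinct members
of $\Omega_1$ have distinct restrictions to $Z_0$, and so that
$\omega(Z_0)$ meets $\omega'(Z_0)$ whenever $\omega,\omega'\in\Omega_1$ have
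intersecting images. Apply Theorem~\ref{thm-model} to the elements
$g_\gamma$ and the set
\[
   Q=\bigcup_{\omega\in\Omega_1}\omega(Z_0).
\]
Let $X=X(k,L)$ be the result, and put $\sigma_\gamma=\sigma_{g_\gamma}$.

Let $B$ be the finite graph whose vertices are all the functions
$Z_0\to L\cup\{\infty\}$, two of them being adjacent if their images are
disjoint. The group $K=H(B)$ is sofic. For $y\in X$ define
\[
   \pi_y\colon\Omega\longrightarrow B,\qquad
   \pi_y(\omega)=\lambda_y\circ\omega|_{Z_0}.
\]
Put $c(\gamma,y)=(\pi_y)_*(a_\gamma)$ if the restriction of $\pi_y$ to
$\Omega_0$ is a full embedding, and $c(\gamma,y)=1$ otherwise.

Now let $x$ have the properties listed in Theorem~\ref{thm-model}. Since
$\lambda_x$ is injective on $Q$, the restriction of $\pi_x$ to $\Omega_1$ is
a full embedding. Item (c) of that theorem also gives
\begin{equation}
\label{eq-names}
   \pi_{g_\delta x}(\omega)=\pi_x(g_\delta^{-1}\omega)
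   \qquad(\delta\in E,\ \omega\in\Omega_0),
\end{equation}
so the restriction of $\pi_{g_\delta x}$ to $\Omega_0$ is a full embedding
too. If $\gamma,\delta,\gamma\delta\in E$, then
\[
   a_{\gamma\delta}=(g_\delta^{-1}a_\gamma g_\delta)\,a_\delta ,
\]
and both factors on the right lie in $H(\Omega_1)$. Applying $(\pi_x)_*$ and
using \eqref{eq-names} we obtain
\[
   c(\gamma\delta,x)=c(\gamma,g_\delta x)\,c(\delta,x).
\]
Together with item (b) of Theorem~\ref{thm-model}, this verifies condition
(a) of Lemma~\ref{lem-cocycle}. As for condition (b), let $\gamma\ne1$. If
$g_\gamma\ne1$, then $g_\gamma x\ne x$. If $g_\gamma=1$, then
$a_\gamma\ne1$, and $c(\gamma,x)\ne1$ because $(\pi_x)_*$ is injective on
$H(\Omega_1)$.
\end{proof}

To apply this to diagram groups we need a result of Guba and Sapir. Let
$\Phi$ be the set of increasing, continuous, piecewise linear maps from
$[0,1]$ into itself, not necessarily onto, that have finitely many
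breakpoints, all dyadic, have slopes that are powers of $2$, and carry
dyadic rationals to dyadic rationals. Declare $\varphi,\psi\in\Phi$ to be
adjacent if the interiors of their images are disjoint. The group $F$ acts
on the graph $\Phi$ by composition.

\begin{theorem}[See \cite{GSdirected,GSorderable}]
\label{thm-GS}
Every countable diagram group embeds into the diagram group of the directed
$2$-complex $\langle\, t\mid t^2=t,\ t=t\,\rangle$ with base $t$, and that
group is isomorphic to $\mathbb{Z}(\Phi)\rtimes F$. \qed
\end{theorem}

\begin{corollary}
Every countable diagram group is sofic.
\end{corollary}

\begin{proof}
Let $d=2$, and let $Z$ be the set of dyadic rationals in $(0,1)$.
Terminating binary expansions give an $F$-equivariant inclusion of $Z$ into
$C$. Each $\varphi\in\Phi$ maps $Z$ into $Z$ and is determined by its
restriction to $Z$, and two members $\varphi$ and $\psi$ of $\Phi$ are
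adjacent if and only if $\varphi(Z)$ and $\psi(Z)$ are disjoint. So
Theorem~\ref{thm-graph-wreath} applies to the group in
Theorem~\ref{thm-GS}.
\end{proof}


\section{Braided Thompson Groups}
\label{sec-braided}

In this last section we shall thicken our graphs into closed surfaces, so
that a surgery performed with braided strands gives rise to a mapping class.

For a compact oriented surface $S$, denote by $\Mod(S)$ the group of
orientation-preserving homeomorphisms that fix the boundary pointwise,
modulo isotopies that do the same. We shall use two standard facts.

\begin{theorem}
\label{thm-mcg}
Let $S$ be a closed, connected, oriented surface.
\begin{enumerate}[\rm (a)]
\item \textup{(See \cite{Grossman}.)} The group $\Mod(S)$ is residually
finite.
\item \textup{(See \cite{ParisRolfsen} or \cite[Theorem 3.18]{FarbMargalit}.)}
Let $S'\subseteq S$ be a compact connected subsurface. If $S'$ and every
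component of its complement have negative Euler characteristic, then
extension by the identity is an injective homomorphism from $\Mod(S')$ to
$\Mod(S)$. \qed
\end{enumerate}
\end{theorem}

Let $P$ be an oriented sphere with $d+1$ holes, arranged symmetrically under
a rotation $\rho$ of order $d+1$. Choose orientation-preserving
parametrizations $b_0,\dots,b_d$ of its boundary circles by the unit circle
in $\mathbb{C}$, with $b_a=\rho^a b_0$. Whenever we glue two parametrized
circles, we shall identify the point with parameter $z$ on one to the point
with parameter $\bar z$ on the other.

Take a copy $P_w$ of $P$ for every word $w$, and glue circle $a$ of $P_w$ to
circle $0$ of $P_{wa}$ for all $a\in A$. The result is a planar surface
$S_\infty$ with one boundary circle. For a tree $D$, denote by $S_D$ the
union of the $P_w$ with $w\in D$.

\begin{definition}
Let $f$ be a homeomorphism of $S_\infty$ that fixes the boundary pointwise.
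We shall say that $f$ is \emph{rigid outside} a tree $D$, with
\emph{underlying element} $g\in V_d$, if each word $w\notin D$ is regular
for $g$, and $f$ maps $P_w$ onto $P_{g(w)}$ by the identity map of $P$. We
shall denote by $\Rib_d$ the group of homeomorphisms that are rigid outside
some tree, modulo the normal subgroup of those that, for some tree $D$, are
supported in $S_D$ and are trivial in $\Mod(S_D)$.
\end{definition}

\begin{remark}
This is the asymptotically rigid mapping class group of $S_\infty$, also
known as the oriented ribbon Higman--Thompson group. If we picture $S_D$ as
a disc with a row of holes, then the braided Higman--Thompson group is the
subgroup in which the holes are braided without being twisted; see
\cite{FunarKapoudjian,SkipperWu}. For $d=2$ this subgroup is the braided
Thompson group of Brin \cite{Brin} and Dehornoy \cite{Dehornoy}.
\end{remark}

\begin{theorem}
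\label{thm-braided}
The group $\Rib_d$ is sofic. In particular the braided Thompson group is
sofic.
\end{theorem}

Before giving the proof we shall lift the surgery of
Section~\ref{sec-surgery} to surfaces.

\begin{definition}
For $x\in X(k,L)$ form a closed oriented surface $S(x)$ as follows. For each
vertex take a copy of $P$, with its boundary circles assigned to the
half-edges of the vertex in their cyclic order. For the root and for each
leg take a copy of a fixed one-holed torus with parametrized boundary. Glue
the circles in pairs according to the matching.
\end{definition}

At a vertex there are $d+1$ choices for the half-edge that is assigned to
circle $0$, and we identify the corresponding copies of $P$ with one another
by powers of $\rho$. With this understanding, isomorphisms of ribbon graphs
induce homeomorphisms of surfaces, compatibly with composition. Since
isomorphisms of connected graphs are unique, $S(x)$ is canonically
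associated to the class $x$. It is connected, and its Euler characteristic
$k(1-d)-|L|-1$ is the same for all $x\in X(k,L)$.

Suppose that $f$ is rigid outside $D$, with underlying element $g$, and that
$D$ is embedded in $x$. Then $D$ is adapted to $(g,x)$. The surfaces $S(x)$
and $S(gx)$ are obtained from $S_D$ and $S_{gD}$, respectively, by gluing on
one and the same collection of other pieces, and perhaps by gluing some
boundary circles to one another. The map $f$ restricts to a homeomorphism
$S_D\to S_{gD}$. This fixes the circle at the root, and it carries the
circle at $u\in\partial D$ to the circle at $g(u)$, preserving
parametrizations. So it extends by the identity on the other pieces to an
orientation-preserving homeomorphism
\[
    f_x\colon S(x)\longrightarrow S(gx).
\]

\begin{lemma}
\label{lem-lift}
The homeomorphism $f_x$ does not depend on the choice of $D$.
\end{lemma}

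\begin{proof}
If two trees will serve, then so will their intersection. It is therefore
enough to consider the effect of adding one word $u$ to $D$. The isomorphism
in the proof of Lemma~\ref{lem-independent} identifies the old piece $P_u$
with the new piece $P_{g(u)}$ by the identity map of $P$, and this is the
restriction of $f$ to $P_u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-braided}]
Let $E\subseteq\Rib_d$ be finite and let $\eta>0$. For each $\gamma\in E$
choose a representative homeomorphism $f^\gamma$, with underlying element
$g_\gamma$. Choose $R$ so large that the tree $D=A^{\le R}$ has the
following two properties:
\begin{enumerate}[\rm (i)]
\item every $f^\gamma$ is rigid outside $D$; and
\item if $\gamma,\delta,\gamma\delta\in E$, then
$(f^{\gamma\delta})^{-1}f^\gamma f^\delta$ is supported in $S_D$ and is
trivial in $\Mod(S_D)$.
\end{enumerate}
Apply Theorem~\ref{thm-model} to the elements $g_\gamma$, with $R+1$ in
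place of $R$. Let $X=X(k,L)$ be the result, and put
$\sigma_\gamma=\sigma_{g_\gamma}$. Fix a closed oriented surface $S$ and
orientation-preserving homeomorphisms $\phi_y\colon S(y)\to S$ for all
$y\in X$. The group $K=\Mod(S)$ is residually finite, and hence sofic.
Define
\[
   c(\gamma,y)=\bigl[\,\phi_{g_\gamma y}\circ f^\gamma_y\circ
   \phi_y^{-1}\,\bigr]\in K
\]
if $f^\gamma_y$ is defined, and $c(\gamma,y)=1$ otherwise.

Let $x$ have the properties listed in Theorem~\ref{thm-model}, and suppose
that $\gamma,\delta,\gamma\delta\in E$. The words outside $g_\delta D$ are
the words $g_\delta(w)$ with $w\notin D$, and on $P_w$ we have
$f^\gamma f^\delta=f^{\gamma\delta}$. By (i) and Lemma~\ref{lem-rules} it
follows that $f^\gamma$ is rigid outside $g_\delta D$. This tree is embedded
in $g_\delta x$, and by Lemma~\ref{lem-lift} we may use it to compute
$f^\gamma_{g_\delta x}$. We find that
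\[
    f^\gamma_{g_\delta x}\circ f^\delta_x=(f^\gamma f^\delta)_x .
\]
By (ii) the right-hand side is isotopic to $f^{\gamma\delta}_x$. Together
with item (b) of Theorem~\ref{thm-model}, this verifies condition (a) of
Lemma~\ref{lem-cocycle}.

For condition (b), let $\gamma\ne1$. If $g_\gamma\ne1$, then
$g_\gamma x\ne x$. If $g_\gamma=1$, then $f^\gamma$ is supported in $S_D$
and is nontrivial in $\Mod(S_D)$, and $f^\gamma_x$ is its extension by the
identity. Because $A^{\le R+1}$ is embedded in $x$, no two boundary circles
of $S_D$ are glued together, and so $S_D$ is a subsurface of $S(x)$. Both it
and the components of its complement are unions of copies of $P$ and of
one-holed tori, so they have negative Euler characteristic. By
Theorem~\ref{thm-mcg} we conclude that $c(\gamma,x)\ne1$, and
Lemma~\ref{lem-cocycle} applies.
\end{proof}


\end{document}
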